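\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\def\proof{\smallskip\noindent {\it Proof: \ }}
\def\endproof{\hfill$\square$\medskip}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\K{\mathbb{K}}
\def\m{\mathfrak{M}}
\newcommand{\field}{{\bf k}}
\DeclareMathOperator{\soc}{Soc}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Char}{char}
\DeclareMathOperator{\vol}{vol}

\title{Socles of modules and face rings without the Buchsbaum hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Novik--Swartz theorem on socles of Buchsbaum modules is extended to all graded modules, and to quotients by one more linear form than the Krull dimension. For an arbitrary simplicial complex, ranks of cup products take the place of Betti numbers. It follows that K\"uhnel's inequalities hold for every complex homotopy equivalent to a closed manifold, and that Sparla's conjectured inequality for centrally symmetric manifolds is true. The strongest form of the socle bound is proved in characteristic two and disproved in every other characteristic. In those characteristics we also construct a homology sphere without the weak Lefschetz property.
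\end{abstract}

\section{Introduction}
The subject of this paper is the socle of a graded module modulo linear forms. Novik and Swartz \cite[Theorem 2.2]{NS} proved that if $M$ is a Buchsbaum module of Krull dimension $d$ and $\Theta$ is a linear system of parameters (l.s.o.p.), then the socle of $M/\Theta M$ contains $\binom dj$ copies of the local cohomology module $H^j(M)$ for each $j<d$. For a Buchsbaum complex $\Delta$ this gives
\begin{equation}\label{old}
\dim\soc(\field[\Delta]/(\Theta))_{p+1}\ge\binom d{p+1}\beta_p(\Delta),
\end{equation}
from which they deduced conjectures of K\"uhnel and Kalai on triangulated manifolds. We first recall what has happened since, and then describe our results.

Equality in (\ref{old}) holds for orientable manifolds \cite{NS-Gor} and for Buchsbaum* complexes \cite{Nagel}, and the resulting duality was extended to Buchsbaum rings in \cite{MNY}. Complexes with isolated singularities were studied in \cite{NS-sing}. K\"uhnel's conjectured bound on the middle Betti number of a manifold was proved in \cite{NS-Klee}, where his bounds on the other Betti numbers were reduced to the Lefschetz property of vertex links. That property is now known in characteristic two \cite{PP,APP,KX}. All of this work on socles and Betti numbers restricts the links of $\Delta$.

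Here we impose no such restriction. Theorem \ref{module} applies to every graded module and contains the Novik--Swartz theorem. Its second part treats $d+1$ linear forms: the kernel of the natural map to the socle is orthogonal to the corresponding kernel for the canonical module. Our main result, Theorem \ref{main}, concerns an arbitrary simplicial complex. Let $d=p+q+1$ and let $r$ be the rank of the cup product $H^p\times H^q\to\field$ evaluated on a homology class. Then (\ref{old}) holds with $r$ in place of $\beta_p$. Moreover, for generic forms,
\begin{equation}\label{new}
\dim\soc(\field[\Delta]/(\theta_1,\dots,\theta_{d+1}))_{p+1}\ge\binom{d+1}{p+1}r
\end{equation}
if $p<q$ and $\Char\field=2$, while half of this bound holds over every field if $p=q$.

The number $r$ is a homotopy invariant. Consequently K\"uhnel's inequalities bound the covering type \cite{KW}, that is, the least number of vertices of a complex with a given homotopy type. This was known for surfaces \cite{BM}; see \cite{AM,GMP} for earlier cohomological estimates in higher dimensions. We also prove Sparla's analog \cite{Sp} of K\"uhnel's inequality for centrally symmetric $2k$-manifolds. It was known for at least $6k+4$ vertices \cite{N05} and was left open in \cite[Remark 4.6]{NS} and \cite{KN}.

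One would like (\ref{new}) to hold over every field. We show that it does not. In characteristic zero it holds for all complexes exactly when $p=1$, and in every odd characteristic it fails for $(p,q)=(3,4)$. A related construction gives, whenever $\Char\field\ne2$, a $6$-dimensional $\field$-homology sphere without the weak Lefschetz property. This disproves the algebraic $g$-conjecture in the form stated in \cite[Section 7.1]{NS}, and with it Conjecture 7.1 there. It is also incompatible with the Lefschetz theorems for homology spheres and cycles over arbitrary fields stated in the preprints \cite{Adi} and \cite[Theorem I]{APP}. It does not affect the theorems in characteristic two or their consequences for triangulations of the sphere.

The paper is organized as follows. Section 2 treats modules. In Section 3 we state the main theorem and prove the parts that hold over every field, and in Section 4 we prove (\ref{new}). Section 5 contains the upper bounds on Betti numbers. The counterexamples and some open problems are in Section 6.

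\section{Socles in terms of duality}
Throughout, $\field$ is an infinite field and $S=\field[x_1,\dots,x_n]$ has irrelevant ideal $\m$. In this section we work in the bounded derived category of Noetherian graded $S$-modules, and $\Hom$ includes maps of all internal degrees. Put $N^\dagger=\mathrm{R}\Hom_S(N,S(-n))[n]$, so that $N^{\dagger\dagger}=N$ and $\field^\dagger=\field$.

Let $U$ be a vector space with basis $\theta_1,\dots,\theta_D$ and a linear map $U\to S_1$, not necessarily injective. We write $H_j(U;N)$ for Koszul homology. When it has finite length, self-duality of the Koszul complex gives a natural isomorphism
\begin{equation}\label{dual}
H_j(U;N^\dagger)\cong H_{D-j}(U;N)^*(-D).
\end{equation}
An element of $\Ext^i_S(\field,M)$ is a map $\field[-i]\to M$, and so it induces a map from $H_0(U;\field[-i])=\Lambda^iU$ to $M/UM$. This defines
$$\varphi_M:\Lambda^iU\otimes\Ext^i_S(\field,M)\longrightarrow\soc(M/UM).$$

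Let $M$ have Krull dimension $d$. Its canonical module $\Omega=H^{-d}(M^\dagger)$ is the graded dual of $H^d(M)$. Dualizing the map $\Omega[d]\to M^\dagger$ gives a triangle
\begin{equation}\label{triangle}
T\to M\to\Omega^\dagger[-d]\to T[1].
\end{equation}
For $i<d$ we have $\Hom(\field[-i],\Omega^\dagger[-d])=\Hom(\Omega,\field[i-d])=0$, and hence $\Ext^i(\field,M)=\Hom(\field[-i],T)$. Composition therefore gives a pairing
$$\Ext^i(\field,M)\times\Hom(T,\field[-i])\to\field.$$
Let $B^i(M)$ be the quotient of $\Ext^i(\field,M)$ by the radical of this pairing. If $i\ge2$, then $\Hom(M,\field[-i])=\Hom(M,\field[1-i])=0$, so the second factor equals $\Hom(\Omega^\dagger[-d-1],\field[-i])=\Ext^{d+1-i}(\field,\Omega)$.

\begin{theorem}\label{module}
Let $M$ be any Noetherian graded $S$-module of Krull dimension $d$, and assume that $M/UM$ has finite length.
\begin{enumerate}
\item There is a decomposition $T\cong T'\oplus\bigoplus_{i<d}B^i(M)[-i]$, and if $D=d$, then
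$$\soc(M/UM)\cong\bigoplus_{i<d}\binom diB^i(M)(-i)\ \oplus\ \soc H_0(U;T')\ \oplus\ \mathcal S(-d),$$
where $\mathcal S$ is a graded submodule of $\soc H^d(M)$.
\item If $D=d+1$ and $2\le i<d$, then the kernels of $\varphi_M$ on $\Lambda^iU\otimes\Ext^i(\field,M)$ and of $\varphi_\Omega$ on $\Lambda^{d+1-i}U\otimes\Ext^{d+1-i}(\field,\Omega)$ are orthogonal under the product of the wedge pairing and the pairing above. Hence the ranks of these two maps add up to at least $\binom{d+1}i\dim B^i(M)$.
\end{enumerate}
\end{theorem}

By Schenzel's criterion \cite[Theorem 2.3]{Sch}, $M$ is Buchsbaum if and only if $T$ is isomorphic to a complex of $\field$-vector spaces. In that case $B^i(M)=H^i(M)$ and $T'=0$, and Part (1) is the theorem of Novik and Swartz.

\proof By the definition of $B^i(M)$, there are maps $B^i(M)[-i]\to T\to B^i(M)[-i]$ whose composite is the identity. There are no nonzero maps $\field[-i]\to\field[-j]$ for $j>i$. So the resulting endomorphism of $\bigoplus B^i(M)[-i]$ is unitriangular, and this sum splits off $T$. From (\ref{dual}) and (\ref{triangle}) we obtain the exact sequence
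$$H_{D-d-1}(U;\Omega)^*(-D)\to H_0(U;T)\to M/UM\to H_{D-d}(U;\Omega)^*(-D).$$
If $D=d$, the first term vanishes, and the socle of the last term is $(\Omega/\m\Omega)^*(-d)=(\soc H^d(M))(-d)$. Taking socles proves (1).

Let $D=d+1$ and $\varphi_M(z)=0$. The image of $z$ in $H_0(U;T)$ then comes from a functional $\lambda$ on $\Omega/U\Omega$. Let $g:T\to\field[-i]$ correspond to $g^\sharp\in\Ext^{d+1-i}(\field,\Omega)$. Thus $g^\sharp$ is dual to the composite $\Omega^\dagger[-d-1]\to T\to\field[-i]$. By naturality of (\ref{dual}), the element $H_0(U;g)(z)$ of $\Lambda^iU$, viewed as a functional on $\Lambda^{d+1-i}U$, is $\xi\mapsto\pm\lambda(\varphi_\Omega(\xi\otimes g^\sharp))$. The pairing of $z$ with any $z'$ is therefore $\pm\lambda(\varphi_\Omega(z'))$, which proves orthogonality. Finally, the codimensions of two orthogonal subspaces add up to at least the rank of the pairing.
\endproof

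\section{Simplicial complexes and cup products}
Let $\Delta$ be a simplicial complex on $[n]$ with face ring $\field[\Delta]$. Homology and cohomology have coefficients in $\field$ unless stated otherwise, and $\st$ denotes the closed star. For $\mu\in H_{p+q}(\Delta)$, let $r_p(\mu)$ be the rank of the pairing
$$H^p(\Delta)\times H^q(\Delta)\to\field,\qquad(\alpha,\beta)\mapsto\langle\alpha\cup\beta,\mu\rangle.$$
For the fundamental class of an orientable manifold, $r_p(\mu)=\beta_p$. Let $s_j(D)$ be the dimension of $\soc(\field[\Delta]/(\theta_1,\dots,\theta_D))_j$ for generic linear forms $\theta_i$.

\begin{theorem}\label{main}
Let $\Delta$ be any simplicial complex, let $p,q\ge1$ and $d=p+q+1$, and let $\mu\in H_{d-1}(\Delta)$. Then
\begin{enumerate}
\item $s_{p+1}(d)\ge\binom d{p+1}r_p(\mu)$;
\item $s_{p+1}(d+1)+s_{q+1}(d+1)\ge\binom{d+1}{p+1}r_p(\mu)$;
\item $s_{p+1}(d+1)\ge\binom{d+1}{p+1}r_p(\mu)$, provided that $p<q$ and either $\Char\field=2$, or $\Char\field=0$ and $p=1$.
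\end{enumerate}
\end{theorem}

We work directly with cochains, since Part (3) requires them. Write $\theta_i=\sum_va_{vi}x_v$, and regard $a_v=(a_{v1},\dots,a_{vD})$ as an element of $E=U^*$. For an oriented face $\sigma=[v_0,\dots,v_j]$, put $a_\sigma=a_{v_0}\wedge\dots\wedge a_{v_j}$ and $x^\sigma=x_{v_0}\cdots x_{v_j}$. Let $\iota_\sigma=\iota_{a_{v_0}}\circ\dots\circ\iota_{a_{v_j}}$ be the corresponding contraction on $\Lambda U$, and let $\sigma^\perp\subseteq U$ be the annihilator of $\{a_v:v\in\sigma\}$. For (1) and (2), the only genericity needed is
\begin{equation}\label{star}
a_\sigma\ne0\quad\mbox{for every face $\sigma$ with at most $d$ vertices.}
\end{equation}
In particular, (1) holds for every l.s.o.p.\ when $\dim\Delta=d-1$.

The Koszul complex $\Lambda U\otimes\field[\Delta]$ has differential $\xi\otimes f\mapsto\sum_v\iota_v\xi\otimes x_vf$. Since $\iota_v\iota_\sigma=0$ for $v\in\sigma$, the formula
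$$\Phi(z)=\sum_\sigma\iota_\sigma z(\sigma)\otimes x^\sigma$$
defines a chain map from the augmented cochain complex $\widetilde C^*(\Delta;\Lambda^jU)$ to the degree $j$ part of the Koszul complex. It induces
$$\varphi_j:\Lambda^jU\otimes\widetilde H^{j-1}(\Delta)\to(\field[\Delta]/(U))_j.$$
The image of $\varphi_j$ lies in the socle. Indeed, for each vertex $w$, every class has a representative $z$ that vanishes on the cone $\st w$, and then $x_w\Phi(z)=0$.

It remains to bound the kernels. Passing to the $(d-1)$-skeleton changes neither these kernels for $j=p+1,q+1$ nor the pairing. So until the end of Section 4 we assume (\ref{star}) and $\dim\Delta=d-1$. Call a cochain $z$ {\em flat} if $\Phi(z)=0$, that is, if $\iota_\sigma z(\sigma)=0$ for all $\sigma$. The next lemma is a form of the standard description of face rings by stresses \cite{Lee,TWW}.

\begin{lemma}\label{quasi}
The image of $\Phi$ is $\bigoplus_{\sigma\in\Delta}\Lambda(\sigma^\perp)\otimes x^\sigma$, and its inclusion in the Koszul complex is a quasi-isomorphism. In particular, a class lies in $\ker\varphi_j$ if and only if it has a flat representative.
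\end{lemma}

\proof The image is as stated because $\iota_\sigma\Lambda U=\Lambda(\sigma^\perp)$. Filter $\field[\Delta]$ by the size of the support of a monomial. The graded pieces of the Koszul complex are then the Koszul complexes of $U$ on the modules $x^\sigma\field[x_v:v\in\sigma]$. As $U$ maps onto the linear forms in these variables with kernel $\sigma^\perp$, such a piece has homology $\Lambda(\sigma^\perp)\otimes x^\sigma$. The last assertion follows from the long exact sequence.
\endproof

Now let $D=d+1=p+q+2$. A volume form identifies $\Lambda^{p+1}U$ with $L:=\Lambda^{q+1}E$, and turns $\iota_\sigma$ into multiplication by $\pm a_\sigma$. For a nonempty face $\rho$ put $J(\rho)=L\cap(a_\rho\wedge\Lambda E)$. For a face $F$, let $J_*(F)$ be the complex of $L$-valued chains of the simplex $F$ whose coefficient on each $\rho$ lies in $J(\rho)$. Let $\varepsilon:J_0(F)\to L$ be the augmentation.

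Extend $\{a_v:v\in F\}$ to a basis of $E$. Then $J_*(F)$ splits as a direct sum over the exterior monomials in this basis. The summand of a monomial is the chain complex of the simplex formed by the vertices of $F$ that occur in it. Hence
\begin{equation}\label{acyclic}
H_i(J_*(F))=0\ \mbox{ for } i>0,\qquad\varepsilon:H_0(J_*(F))\cong\{w\in L:a_F\wedge w=0\}.
\end{equation}

A {\em lift} of a flat cocycle $z\in Z^p(\Delta;L)$ is a family of linear maps $f:C_{p+i}(\Delta)\to C_i(\Delta;L)$, $i\ge0$, with $f(F)\in J_i(F)$, $\varepsilon f=z$ on $C_p$, and $\partial f=f\partial$. By (\ref{acyclic}) and the acyclic carrier argument, lifts exist, and any two differ by $\partial g+g\partial$ with $g(F)\in J_{i+1}(F)$.

Apply the same argument with all $L$-valued chains of $F$ as the carrier. It shows that $f$ is chain homotopic to the cap product
\begin{equation}\label{cap}
[v_0,\dots,v_{p+i}]\mapsto z(v_i,\dots,v_{p+i})\,[v_0,\dots,v_i].
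\end{equation}
For a $q$-face $\tau$ the space $J(\tau)$ is spanned by $a_\tau$. Thus there are scalars $\omega_\tau$ such that
\begin{equation}\label{stress}
z\cap\mu\quad\mbox{is homologous to}\quad f(\mu)=\sum_{\dim\tau=q}\omega_\tau a_\tau[\tau].
\end{equation}

\begin{proposition}\label{orth}
If $D=d+1$, then $\ker\varphi_{p+1}$ and $\ker\varphi_{q+1}$ are orthogonal under the pairing $(\xi\otimes\alpha,\xi'\otimes\beta)\mapsto\langle\alpha\cup\beta,\mu\rangle\,\xi\wedge\xi'$.
\end{proposition}

\proof Choose flat representatives $z$ and $z'$. By (\ref{stress}), their pairing is, up to sign, $\sum_\tau\omega_\tau\iota_\tau z'(\tau)=0$.
\endproof

\noindent{\it Proof of Theorem \ref{main}(1),(2): \ } The pairing in Proposition \ref{orth} has rank $\binom{d+1}{p+1}r_p(\mu)$, which gives (2). For (1), let $V$ be spanned by $\theta_1,\dots,\theta_d$, and adjoin a basis vector $\theta_{d+1}$ that maps to zero in $S_1$. Then $(\theta_{d+1}\wedge\Lambda^qV)\otimes H^q(\Delta)$ lies in $\ker\varphi_{q+1}$. It pairs with $\Lambda^{p+1}V\otimes H^p(\Delta)$ with rank $\binom d{p+1}r_p(\mu)$. So $\varphi_{p+1}$ has at least this rank on the latter space.
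\endproof

\section{Generic linear forms}
In this section we prove Theorem \ref{main}(3). Ranks of matrices take their generic values on a dense open set, so we may work over the field $\K$ generated over the prime field by indeterminates $a_{vi}$. We show that for every flat cocycle $z$, and every cycle $\mu$ over the prime field, all the coefficients $\omega_\tau$ in (\ref{stress}) vanish. Then $\ker\varphi_{p+1}$ lies in the radical of the pairing of Proposition \ref{orth}. By linearity the same holds for all $\mu$, and (3) follows.

The coefficient $\omega_\tau$ is a local quantity. Fix a $q$-face $\tau$. Let $c$ be a $(d-1)$-chain whose faces all contain $\tau$ and whose boundary involves no face containing $\tau$. The main example is $c=\mu^\tau:=\sum_{F\supseteq\tau}\mu_FF$. Let $z$ be a flat cocycle on a subcomplex $\Gamma$ that supports $c$, and let $\omega(z,c)a_\tau$ be the coefficient of $\tau$ in $f(c)$.

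\begin{lemma}\label{local}
The number $\omega(z,c)$ does not depend on the lift $f$, and so it is bilinear. It vanishes if $z=\delta y$ and $\Phi(y)$ is zero in $H_1(U;\K[\Gamma])$.
\end{lemma}

\proof Two lifts differ by $\partial g+g\partial$. Here $g(c)=0$ because $J_{q+1}=0$, and $g(\partial c)$ does not involve $\tau$. This proves the first claim.

For the second, Lemma \ref{quasi} allows us to change $y$ by a coboundary so that it becomes flat. For each $(p-1)$-face $\eta$ choose $g(\eta)\in J_0(\eta)$ with $\varepsilon g(\eta)=y(\eta)$. Setting $f=g\partial$ on $C_p$ and $f=0$ in higher dimensions gives a lift.
\endproof

Suppose first that $\Char\field=0$ and $p=1$. Pick $v\in\tau$. The link of $v$ in $\mu$ is a cycle of dimension $q\ge2$, and hence a sum of minimal cycles $\nu$. By Fogelsanger's theorem \cite{Fog}, the graph of the support $|\nu|$ of a minimal $q$-cycle is generically $(q+1)$-rigid. By Lemma \ref{quasi}, $H_1(v^\perp;\K[|\nu|])_2$ is the space of infinitesimal motions of this graph modulo the trivial ones, so it is zero. It equals $H_1(U;\K[\Gamma])_2$ for the cone $\Gamma=v*|\nu|$, on which $z$ is a coboundary. Lemma \ref{local} shows that each $\nu$ contributes zero to $\omega_\tau$.

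For the rest of the section the characteristic is two and $p<q$. Put $\Theta=(\theta_1,\dots,\theta_d)$ and $\ell=\theta_{d+1}$. Let $\bar a_v\in\K^d$ consist of the first $d$ coordinates of $a_v$, and for a $d$-set $F$ let $[F]=\det(\bar a_v)_{v\in F}$. By Lemma \ref{quasi} applied to $\Theta$, there is a unique functional $\vol$ on $(\K[\Delta]/(\Theta))_d$ with $\vol(x^F)=\mu_F/[F]$ for all $(d-1)$-faces $F$.

For a $(p-1)$-cochain $y$, write $\Phi(y)=\sum_i\theta_i\otimes h_i$ and put $h(y)=h_{d+1}$. This is a form of degree $p$.

\begin{lemma}\label{formula}
If $y$ is a $(p-1)$-cochain on $\st\tau$ and $\delta y$ is flat, then $\omega(\delta y,\mu^\tau)=\vol(h(y)x^\tau)$.
\end{lemma}

\proof Both sides depend only on the class of $\Phi(y)$ in $H_1(U;\K[\st\tau])$. For the left side this is Lemma \ref{local}. For the right side, the coefficient of $\ell$ in a Koszul boundary lies in $(\Theta)$.

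Since $\K[\st\tau]$ is a polynomial ring over $\K[\lk\tau]$, the Koszul complex of $\tau^\perp$ on $\K[\lk\tau]$ is a quasi-isomorphic subcomplex of that of $U$ on $\K[\st\tau]$. The line $\Lambda^{p+1}\tau^\perp$ corresponds to $\K a_\tau\subseteq L$. So by Lemma \ref{quasi} for the link, we may assume that $y=y_0a_\tau$, where $y_0$ is a scalar cochain supported on $\lk\tau$.

Now $\delta y$ is supported on faces with exactly one vertex in $\tau$. If the vertices of $\tau$ are ordered first, then (\ref{cap}) is itself a lift. It gives $\omega(\delta y,\mu^\tau)=\sum_\eta\mu_{\tau\cup\eta}\,y_0(\eta)$. On the other hand $h(y)=\sum_\eta y_0(\eta)[\tau\cup\eta]x^\eta$, so $\vol(h(y)x^\tau)$ is the same sum.
\endproof

The next lemma is the differential identity discovered by Papadakis and Petrotou \cite{PP} and extended in \cite{APP,KX}. We include a short proof by Pfaffians. Write $\tau=\tau'\sqcup\tau''$ with $|\tau''|=p$, so that $|\tau'|=d-2p\ge2$. Partition $[d]$ into singletons $I_v$ for $v\in\tau'$ and pairs $I_v$ for $v\in\tau''$. Put $\nabla=\prod_{v\in\tau}\prod_{i\in I_v}\partial/\partial a_{vi}$.

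\begin{lemma}\label{pf}
For every form $h$ of degree $p$ over $\K$, we have $\nabla\vol(x^{\tau'}h^2)=\vol(x^\tau h)^2$.
\end{lemma}

\proof View $\vol$ as a functional on polynomials. Then both sides are additive in $\mu$, and in the full simplex $\mu$ is a sum of boundaries of $(d+1)$-sets. So assume that $\mu=\partial G$. Put $\lambda_v=[G\setminus v]$ for $v\in G$ and $\lambda_v=0$ otherwise. Then $\sum_v\lambda_v\bar a_v=0$ and $\vol(g)=g(\lambda)/\lambda^G$. Both sides vanish unless $\tau'\subseteq G$, so we assume this.

The left side is $\nabla(h(\lambda)^2/\lambda^{G\setminus\tau'})$. Derivations commute with multiplication by squares, so it suffices to show that
\begin{equation}\label{pfaff}
\nabla\lambda^{G\setminus\tau'}=(\lambda^{\tau''})^2.
\end{equation}
Put $w_v=\lambda_v\bar a_v$ and fix $v_0\in G\setminus\tau'$. As $w_{v_0}=\sum_{v\ne v_0}w_v$, the tensor $\sum_vw_v\otimes w_v$ is alternating. It corresponds to the $2$-vector
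$$P=\sum_{i<j}\Big(\sum_v\lambda_v^2a_{vi}a_{vj}\Big)e_i\wedge e_j=\sum_{u<v\ \mathrm{in}\ G\setminus v_0}w_u\wedge w_v.$$
Let $P^{(p)}$ be its $p$th divided power. A set of size $2p$ has an odd number of perfect matchings. The second expression for $P$ therefore gives
$$w_{\tau'}\wedge P^{(p)}=w_{G\setminus v_0}=\lambda^Ge_1\wedge\dots\wedge e_d.$$
Thus $\lambda^{G\setminus\tau'}$ is the coordinate of $\bar a_{\tau'}\wedge P^{(p)}$.

Expand this coordinate using the first expression for $P$, and treat the $\lambda_v^2$ as constants. Each term contains exactly one factor $a_{vi}$ for each $i\in[d]$. The only term that $\nabla$ does not kill is $(\lambda^{\tau''})^2\prod_{v\in\tau}\prod_{i\in I_v}a_{vi}$. This proves (\ref{pfaff}).
\endproof

\noindent{\it Proof of Theorem \ref{main}(3) in characteristic two: \ } Pick distinct $v,w\in\tau'$. On $\st v$ write $z=\delta y$, and let $h=h(y)$. Since $z$ is flat, $\Phi(y)$ is a Koszul cycle. So $\ell h\in(\Theta)$ in $\K[\st v]$, and hence $\ell x_vh=0$ in $\K[\Delta]/(\Theta)$. It follows that
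$$0=\vol(\ell\,x^{\tau'\setminus w}h^2)=\sum_ua_{u,d+1}\vol(x_ux^{\tau'\setminus w}h^2).$$
The coefficients of $h^2$ are squares, and the values of $\vol$ on monomials do not involve the $a_{u,d+1}$. Differentiating with respect to $a_{w,d+1}$ therefore gives $\vol(x^{\tau'}h^2)=0$. By Lemmas \ref{pf} and \ref{formula}, $\omega_\tau=\vol(x^\tau h)=0$.
\endproof

\section{Upper bounds on Betti numbers}
Here we convert Theorem \ref{main} into bounds in terms of the number of vertices. A complex is {\em centrally symmetric} if it has a free simplicial involution.

\begin{theorem}\label{bounds}
Let $\Delta$ be any simplicial complex with $n$ vertices, let $0\ne\mu\in H_{d-1}(\Delta;\field)$ with $d\ge3$, and write $r_p=r_p(\mu)$.
\begin{enumerate}
\item If $d-1=2k$, then $\binom{2k+1}kr_k\le\binom{n-k-2}{k+1}$.
\item If $\Char\field=2$ and $1\le p<(d-1)/2$, then $\binom{d+1}{p+1}r_p\le\binom{n-d+p-1}{p+1}$.
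\item If $\Char\field=2$ and $d-1=2k$, then $\binom{2k+1}k\sum_{p=1}^{2k-1}r_p\le\binom{n-k-2}{k+1}$.
\item If in addition $\Delta$ is centrally symmetric and $n=2m$, then
$$\binom{2k+1}k\sum_{p=1}^{2k-1}r_p\le4^{k+1}\binom{(m-1)/2}{k+1}.$$
\end{enumerate}
\end{theorem}

Take $D=d+1$. Since $\mu\ne0$, we have $n\ge D$, and so $s_j(D)\le\binom{n-D+j-1}j$. Parts (1) and (2) now follow from Theorem \ref{main}(2),(3).

For the other two parts we may assume that $\field$ is algebraically closed. We view $\field[\Delta]$ as a quotient of a ring $A$. In (3) we take $A=S$. In (4) antipodal vertices are not adjacent, so we take $A=\field[x_1,y_1,\dots,x_m,y_m]/(x_1y_1,\dots,x_my_m)$. If $n=D$ in (3), then all $s_j(D)$ with $j\ge1$ vanish, and hence so do the $r_p$. If $m<D$ in (4), then $\Delta$ is the boundary of the cross-polytope with $m=2k+1$, and both sides vanish. In the remaining cases a generic $U$ is a regular sequence on $A$, and $N_j:=\dim(A/(U))_j$ is positive for $j\le k+1$.

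\begin{lemma}\label{lym}
We have $\sum_{j\le k+1}s_j(D)/N_j\le1$.
\end{lemma}

\proof We claim that for $j\le k$ every subspace $I\subseteq(A/(U))_j$ satisfies
\begin{equation}\label{nm}
\dim(\m_1I)/N_{j+1}\ge\dim I/N_j.
\end{equation}
The pairs $(U,I)$ that violate (\ref{nm}) form a closed subset of a Grassmann bundle over the space of regular sequences. It is therefore enough to find one good $U$.

Take $\theta_i=x_i$ in (3) and $\theta_i=x_i-y_i$ in (4). Then $A/(U)$ is a tensor product of copies of $\field[x]$, $\field[x]/(x^2)$ and $\field[x,y]/(xy)$. Passing to initial monomials reduces (\ref{nm}) to the normalized matching property of its poset of monomials. Each factor, truncated in degree $k+1$, has this property and has log-concave rank numbers. Products of such posets again have both properties \cite{Harper,HK}. This proves the claim.

Let $I_j$ be the kernel of $(A/(U))_j\to(\field[\Delta]/(U))_j$. Applying (\ref{nm}) to the preimage of the socle gives $(\dim I_j+s_j(D))/N_j\le\dim I_{j+1}/N_{j+1}$ for $j\le k$. Add these inequalities, and use $\dim I_{k+1}+s_{k+1}(D)\le N_{k+1}$.
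\endproof

\noindent{\it Proof of Theorem \ref{bounds}(3),(4): \ } We first check that $N_j/\binom Dj\le N_{k+1}/\binom D{k+1}$ whenever $2\le j\le k$ and $r_{j-1}>0$. In (3), Part (2) gives $n-D+j-1\ge D$. So for $i\ge j$ we have $N_{i+1}/N_i=(n-D+i)/(i+1)\ge(D-i)/(i+1)$, as needed. In (4),
$$\sum_jN_jt^j=(1+t)^D\Big(\frac{1+t}{1-t}\Big)^{m-D}.$$
The second factor has nonnegative coefficients, and $\binom D{j-i}/\binom Dj$ is nondecreasing in $j$ for each $i\ge 0$. This again gives the claim.

Theorem \ref{main} and Lemma \ref{lym} now yield
$$\binom{2k+2}{k+1}\Big(r_1+\dots+r_{k-1}+\frac{r_k}2\Big)\le N_{k+1}.$$
As $r_p=r_{2k-p}$, the left side equals $\binom{2k+1}k\sum_{p=1}^{2k-1}r_p$. In (3), $N_{k+1}=\binom{n-k-2}{k+1}$. In (4), the substitution $s=4t/(1-t)^2$ gives
$$N_{k+1}=\operatorname{Res}_{t=0}\frac{(1+t)^m(1-t)^{2k+2-m}}{t^{k+2}}\,dt=4^{k+1}\operatorname{Res}_{s=0}\frac{(1+s)^{(m-1)/2}}{s^{k+2}}\,ds,$$
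which is the stated bound.
\endproof

\begin{corollary}
Let $\Delta$ be homotopy equivalent to a closed connected $(d-1)$-manifold. Then Theorem \ref{bounds} holds with $r_p=\beta_p(\Delta;\F_2)$. In particular, if $d-1=2k$, then
$$(-1)^k\binom{2k+1}k(\chi(\Delta)-2)\le\binom{n-k-2}{k+1}.$$
If $\Delta$ is also centrally symmetric with $2m$ vertices, then the left side is at most $4^{k+1}\binom{(m-1)/2}{k+1}$.
\end{corollary}

\proof Use Poincar\'e duality mod $2$ and the inequality $|\chi-2|\le\sum_{p=1}^{2k-1}\beta_p$.
\endproof

The last assertion contains Sparla's inequality. It is sharp for every $k$, by the triangulations of $S^k\times S^k$ with $4k+4$ vertices in \cite{KN}. Together with the triangulations in \cite{CK,Lutz}, the corollary also shows that the covering types of the $K3$ surface and of $S^3\times S^3$ are $16$ and $13$.

\section{Examples and open problems}
\subsection{The role of characteristic two}

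\begin{theorem}\label{counter}
Suppose that $\Char\field=0$ and $2\le p<q$, or that $\Char\field$ is odd and $(p,q)=(3,4)$. Then there are a complex $\Delta$ and a class $\mu\in H_{p+q}(\Delta)$ with $s_{p+1}(d+1)<\binom{d+1}{p+1}r_p(\mu)$.
\end{theorem}

\proof Let $D=p+q+2$, and let $X$ be the $q$-skeleton of the simplex on $D+1$ vertices. The group $H=H^q(X;\Z)$ is free. Let $b$ be its rank, and let $\sigma^*\in H$ be the class dual to a facet $\sigma$. For a nonempty face $\rho$, let $X\setminus\rho$ consist of the faces not containing $\rho$. This complex is $(q-1)$-connected. Hence $H_\rho:=H^q(X,X\setminus\rho;\Z)$ is the subgroup of $H$ generated by the $\sigma^*$ with $\sigma\supseteq\rho$.

\smallskip\noindent{\it Step 1: a system of chains.} Let $B_\rho=K(H_\rho,p-1)$ be the standard functorial Eilenberg--MacLane complex, so that $B_\sigma\subseteq B_\rho$ for $\sigma\supseteq\rho$. The double complex $\bigoplus_{\rho\ne\emptyset}[\rho]\otimes C_*(B_\rho)$ has $E^1_{s,t}=\bigoplus_{\dim\rho=s}H_t(B_\rho)$. The element $e=\sum_\sigma[\sigma]\otimes\sigma^*$ of $E^1_{q,p-1}$ satisfies $d^1e=0$, because coboundaries vanish in $H$. The higher differentials of $e$ land in the rows $p\le t\le p+q-2$.

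In characteristic zero the only nonzero rows are $t=w(p-1)$, and multiplication by $2$ on $H$ acts on such a row by $2^w$. For $(p,q)=(3,4)$ each $B_\rho$ is homotopy equivalent to a power of $\mathbb{CP}^\infty$. The only relevant nonzero row is then $t=4$, on which multiplication by $-1$ acts trivially, whereas it negates $e$. In both cases the eigenvalues differ, so $e$ survives. We obtain a cycle $\sum[\rho]\otimes\mu_\rho$ in which $\mu_\sigma$ represents $\sigma^*$ for each facet $\sigma$.

Starting with the facets and attaching cells, choose finite polyhedra $K_\rho$ with compatible maps to $B_\rho$ as follows. Each $K_\rho$ contains the support of $\mu_\rho$ and all $K_\sigma$ with $\sigma\supseteq\rho$, and $K_\rho\to B_\rho$ is an isomorphism on $H_t$ for $t\le p-1$. Put
$$W=Y_\emptyset=X\times\mathrm{cone}\Big(\bigcup_\rho K_\rho\Big),\qquad Y_\rho=(\st_X\rho)\times K_\rho\quad(\rho\ne\emptyset).$$
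Triangulate $W$, on new vertices, so that all $Y_\rho$ are subcomplexes. The projections $Y_\rho\to K_\rho$ are compatible homotopy equivalences, so we may take $\mu_\rho$ to be a simplicial chain of $Y_\rho$.

\smallskip\noindent{\it Step 2: the complex and the cycle.} Let $\Delta_0=\bigcup_{\rho\in X}\rho*Y_\rho$, the union including $\rho=\emptyset$. The projection $W\to X$ sends $Y_\rho$ into $\st_X\rho$, so it extends linearly along the joins to a retraction $\Delta_0\to X$. With suitable signs, the boundary of $\sum_{\rho\ne\emptyset}\pm\rho*\mu_\rho$ is a $(p+q-1)$-cycle of $W$. It bounds in $W$, since $W\simeq X$. Adding a chain of $W$ we obtain a cycle $\mu$.

An element $\gamma\in H_q(X)=\Hom(H,\field)$ determines a class in $H^{p-1}(\bigcup_vY_v)$. Represent it by a cocycle $y$ and extend $y$ by zero. Let $\alpha$ equal $\delta y$ on faces meeting $X$, and zero on $W$. This is a cocycle, supported on faces with exactly one vertex in $X$. If the vertices of $X$ are ordered first, then (\ref{cap}) gives $\alpha\cap\mu=\pm\sum_\sigma y(\mu_\sigma)\sigma=\pm\gamma$. Since $X$ is a retract, $r_p(\mu)\ge b$.

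Now replace each vertex of $W$ by $D+1$ copies. Let $\Delta$ consist of the sets that project to faces of $\Delta_0$. The projection is a homotopy equivalence, so $\Delta$ also has a class with $r_p\ge b$.

\smallskip\noindent{\it Step 3: the socle.} Consider the poset of faces $F$ of $\Delta_0$ that meet $W$. Let $P_F$ be the polynomial ring on the vertices of $\Delta$ lying over $F$. The restriction maps between these rings give a complex of $S$-modules with $\mathcal P^t=\bigoplus_{F_0\subset\dots\subset F_t}P_{F_0}$.

In the multidegree of a monomial whose support projects to $G$, this is the cochain complex of the poset $\{F:F\supseteq G\}$. If $G$ is not a face, that poset is empty. If $G$ is a face meeting $W$, it is a cone. If $G=\rho\in X$, it retracts onto the face poset of $Y_\rho$. Thus $H^0(\mathcal P)=\field[\Delta]$, and
$$H^t(\mathcal P)=\bigoplus_{\rho\in X}x^\rho\,\field[x_v:v\in\rho]\otimes H^t(Y_\rho)\qquad(t\ge1).$$

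Each $P_F$ has more than $D$ variables. So a generic $U$ is regular on $\mathcal P$, and $\mathcal P^0/U\mathcal P^0$ has no socle. Hence $\soc(\field[\Delta]/(U))$ maps to zero in $H^0(\mathcal P/U\mathcal P)$, and the hyperhomology spectral sequence gives
$$s_{p+1}(D)\le\sum_{t\ge1}\dim H_{t+1}(U;H^t(\mathcal P))_{p+1}.$$
The terms with $t<p-1$ vanish because $H^t(Y_\rho)=0$. Those with $t\ge p$ vanish for degree reasons, since $H^p(W)=0$.

By Gr\"abe's description \cite{Gr}, the canonical module of the Cohen--Macaulay ring $\field[X]$ is $\Omega=\bigoplus_\rho x^\rho\field[x_v:v\in\rho]\otimes H_q(X,X\setminus\rho)$, with the natural maps. So $H^{p-1}(\mathcal P)$ is its positive degree part $\Omega_+$, and $\Omega/\Omega_+=\field^b$. In degree $p+1$ we obtain the exact sequence
$$0\to H_{p+1}(U;\Omega)\to\Lambda^{p+1}U\otimes\field^b\to H_p(U;\Omega_+)\to H_p(U;\Omega).$$
By (\ref{dual}), the two terms involving $\Omega$ are dual to $H_0(U;\field[X])_{q+1}$ and $H_1(U;\field[X])_{q+1}$. Up to degree $q+1$, the ring $\field[X]$ is a polynomial ring in $D+1$ variables. These spaces therefore have dimensions $1$ and $0$, and $s_{p+1}(D)\le\binom D{p+1}b-1$.
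\endproof

\subsection{The algebraic $g$-conjecture}
Put $R=\Z[1/2]$. An {\em $R$-homology sphere} is a pure complex in which the link of every face, including the empty one, has the $R$-homology of a sphere of its dimension. Such a complex is a $\field$-homology sphere whenever $\Char\field\ne2$. From now on $X$ is the $3$-skeleton of the $8$-simplex.

\begin{theorem}\label{sphere}
There is a $6$-dimensional $R$-homology sphere $\Sigma$ that contains $X$ as a subcomplex. If $\Char\field\ne2$, then for every l.s.o.p.\ $\Theta$ and every linear form $\ell$, the map
$$\cdot\,\ell:(\field[\Sigma]/(\Theta))_3\to(\field[\Sigma]/(\Theta))_4$$
between spaces of equal dimension is not surjective.
\end{theorem}

The second statement follows from the first. The cokernel maps onto $(\field[X]/(\Theta,\ell))_4$. This is the degree $4$ part of a polynomial ring in nine variables modulo eight linear forms, so it is nonzero.

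The construction rests on the fact that van Kampen's obstruction to embedding $X$ in $S^6$ has order two. We use it in the following form. Let $Z=H_3(X;R)$, and regard each oriented facet $\sigma$ as giving a functional $\sigma^*$ on $Z$.

\begin{lemma}\label{vk}
The $R$-module $\Lambda^2Z^*$ is spanned by the elements $\sigma^*\wedge\tau^*$ with $\sigma\cap\tau\ne\emptyset$.
\end{lemma}

\proof Work modulo these elements. For an ordering $\pi=(v_0,\dots,v_8)$ of the vertices, put $[\pi]=[v_0v_1v_2v_3]^*\wedge[v_4v_5v_6v_7]^*$. The relation $\sum_w[wv_1v_2v_3]^*=0$ shows that exchanging $v_0$ and $v_8$ changes the sign of $[\pi]$. The same holds for each $v_i$, $i<8$, in place of $v_0$. So $[\pi]$ is alternating in $\pi$. Exchanging the two blocks of four is an even permutation, yet it changes the sign of the wedge product. Hence $2[\pi]=0$.
\endproof

\begin{lemma}\label{basis}
The complex $X$ has a PL embedding in a closed oriented $2$-connected $6$-manifold $M$ with the following property. The module $H_3(M;R)$ has a symplectic basis whose hyperbolic pairs are labeled by vertices of $X$, such that a pair labeled $v$ is orthogonal to all $3$-cycles of $X\setminus v$.
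\end{lemma}

\proof A generic linear map $X\to\mathbb R^6$ is an immersion. Let $N$ be the induced regular neighborhood, an oriented $6$-manifold with spine $X$. Its double $M_0=\partial(N\times[0,1])$ is $2$-connected.

Let $\sigma_j$ be the facets that miss a fixed vertex. The $\sigma_j^*$ form a basis of $Z^*$; let $\gamma_j$ be the dual basis of $Z$. The doubled cocores of the $\sigma_j$ are disjoint spheres. They define a linear map $\kappa:Z^*\to H_3(M_0;R)$ with
$$H_3(M_0;R)=Z\oplus\kappa(Z^*),\qquad\kappa(\phi)\cdot\gamma=\phi(\gamma),\qquad\kappa(\phi)\cdot\kappa(\psi)=0.$$

By Lemma \ref{vk}, the intersection form on $Z$ can be written as $\sum_t\phi_t\wedge\psi_t$, where $\phi_t$ and $\psi_t$ both vanish on the cycles of $X\setminus v_t$ for some vertex $v_t$. Form $M$ by adding to $M_0$, away from $X$, one connected summand $S^3\times S^3$ for each $t$, with hyperbolic pair $e_t,f_t$. Put
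$$e_t'=e_t+\kappa(\phi_t),\qquad f_t'=f_t+\kappa(\psi_t),\qquad\gamma'=\gamma+\sum_t\big(\psi_t(\gamma)e_t'-\phi_t(\gamma)f_t'\big).$$
Then $\gamma'$ is orthogonal to all $e_t'$ and $f_t'$. By the choice of $\phi_t$ and $\psi_t$ it is also orthogonal to $Z$. So the pairs $(e_t',f_t')$ and $(\kappa(\sigma_j^*),\gamma_j')$ form a symplectic basis. Label the former by $v_t$ and the latter by any vertex of $\sigma_j$.
\endproof

The last lemma adapts an argument of Adiprasito and Pat\'akov\'a \cite{AP} from PL manifolds to homology spheres.

\begin{lemma}\label{undo}
If an $R$-homology sphere contains a subdivision of $X$, then some $R$-homology sphere of the same dimension contains $X$.
\end{lemma}

\proof Every subdivision is refined by an iterated derived subdivision, and subdivisions of a subcomplex extend \cite[Chapter 1]{Zee}. So it suffices to undo a single stellar subdivision $X'$ of a complex $X''$, at a face $\sigma$ and with new vertex $w$. Fix $u\in\sigma$.

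Subdivide stellarly all faces of the sphere not in $X'$, in order of decreasing dimension. Each face is now the union of a face $\rho\in X'$ with a chain of old faces that lie outside $X'$ and contain $\rho$. The link condition $\lk u\cap\lk w=\lk\{u,w\}$ holds in $X'$, and by this description it holds in the whole sphere. Contracting $w$ to $u$ turns $X'$ into $X''$.

Such a contraction preserves homology spheres; compare \cite{NN}. Indeed, it has contractible fibers and so preserves the homotopy type. Each new link is an old link, or a contraction of an old link that satisfies the link condition, or the link of a face $G\cup u$ with $G\cup\{u,w\}$ an old face. In the last case it is the union of the acyclic complexes $\lk(G\cup u)\setminus w$ and $\lk(G\cup w)\setminus u$ along the homology sphere $\lk(G\cup\{u,w\})$.
\endproof

\noindent{\it Proof of Theorem \ref{sphere}: \ } Take $M$ from Lemma \ref{basis}, and multiply the basis elements by powers of $2$ to make them integral. Represent each such class $c$, with label $v(c)$, by a $3$-sphere $S_c$ in general position with respect to $X$ and to the other spheres.

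The intersection numbers of $S_c$ with the facets of $X\setminus v(c)$ form a cochain that vanishes on all cycles. As $X\setminus v(c)$ is $2$-connected, this cochain is an integral coboundary. We make it zero by taking connected sums of $S_c$ with small $3$-spheres linking triangles of $X$. This does not change the class $c$.

Spheres with different labels also have intersection number zero. The manifold $M$ is simply connected, and a generic $2$-disk misses any $3$-dimensional polyhedron in it. So the Whitney trick \cite[Chapter 5]{RS} makes spheres with different labels disjoint, and makes $S_c$ meet $X$ only in the interiors of facets containing $v(c)$.

Choose small conical neighborhoods of the vertices that miss all spheres. Join each point of $S_c\cap X$ to the boundary of the neighborhood of $v(c)$ by an arc inside its facet, with all arcs disjoint. Remove a small disk of $S_c$ at this point. Replace it by a thin tube around the arc, followed by the cone from $v(c)$ over the end of the tube. Now $S_c$ is a singular sphere in the same class that meets $X$ at most in $v(c)$.

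For each vertex $v$, take the union of $v$ and the spheres labeled $v$, and connect it by generic arcs. The result is homotopy equivalent to a wedge of circles and $3$-spheres. Fill the circles by generic $2$-disks. Their interiors are embedded and miss everything else. We obtain disjoint polyhedra $Q_v$ with $Q_v\cap X=\{v\}$. Each is homotopy equivalent to a wedge of $3$-spheres representing the classes labeled $v$.

Let $N_v$ be disjoint derived neighborhoods of the $Q_v$. The intersection form of $N_v$ is unimodular over $R$, so the $5$-manifold $\partial N_v$ has the $R$-homology of $S^5$. Replace each $N_v$ by the cone over $\partial N_v$. The result $\Sigma'$ is an $R$-homology manifold. The map $\bigoplus_vH_3(N_v;R)\to H_3(M;R)$ is an isomorphism, so $\Sigma'$ has the $R$-homology of $S^6$. Finally, $N_v\cap X$ is a cone with apex $v$ over $\partial N_v\cap X$. Hence $\Sigma'$ contains a subdivision of $X$, and Lemma \ref{undo} applies.
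\endproof

\subsection{Open problems}
Theorems \ref{main} and \ref{counter} decide (\ref{new}) for all $1\le p<q$ in characteristics zero and two. In odd characteristic we have disproved it only for $(p,q)=(3,4)$. Our examples are large, and they do not answer the following numerical questions.

\begin{question}
Do Parts (2)--(4) of Theorem \ref{bounds} hold when $\Char\field\ne2$?
\end{question}

\begin{question}
Is the $g$-vector of every rational homology sphere the Hilbert function of a standard graded algebra?
\end{question}

\end{document}
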